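\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,enumerate}
\usepackage[margin=25mm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem*{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cE}{\mathcal E}
\newcommand{\e}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Symp}{Symp}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Dehn twists and braid groups in closed symplectic 4-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every Dehn twist on a closed minimal symplectic 4-manifold other
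than $S^2\times S^2$ has infinite order up to symplectic isotopy. More
generally, the twists along any $ADE$ configuration of Lagrangian spheres in
such a manifold generate a copy of the Artin group.
\end{abstract}

\maketitle

\section{Introduction}

Seidel discovered that the square of the Dehn twist $\tau_L$ along a Lagrangian
sphere $L$ in a symplectic 4-manifold, which is always smoothly isotopic to the
identity, can be non-trivial as a symplectic mapping class. One of his results
reads as follows (see \cite[\S\,2]{Sei-1}).

\begin{thm}[Seidel, \cite{Sei-1}]\label{t:seidel}
Let $X$ be a closed minimal symplectic $4$-manifold, neither rational nor ruled,
with $b_1=0$ and $b_2\geq3$. Then $[\tau_L]^2\neq1$ in $\pi_0\Symp(X)$ for every
Lagrangian sphere $L\subset X$.
\end{thm}

This leaves open whether a higher power of $\tau_L$ can be trivial. Infinite
order has been established for special classes of closed manifolds. Seidel
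\cite{Sei-2} used gradings to treat K3 and Enriques surfaces containing two
disjoint Lagrangian spheres. Tonkonog \cite{T} used holomorphic involutions to
treat vanishing cycles in certain divisors, including the surfaces of degree at
least $3$ in $\CP^3$. For rational surfaces, see Li-Li-Wu \cite{LLW}. Smirnov
\cite{Sm-1,Sm-2} studied quartics and other K\"ahler K3 surfaces with family
Seiberg-Witten invariants, and Mu\~noz-Ech\'aniz \cite{ME} extended that method
to every Lagrangian sphere in every symplectic K3 surface. Their arguments need
$c_1=0$. For a class of manifolds with $b^+>1$, the question was recently posed
by Du \cite[Question\,1.3]{Du}.

There is a more general problem. Let $\Gamma$ be a disjoint union of Dynkin
diagrams of type $A$, $D$, or $E$. A \emph{$\Gamma$-configuration} in $X$ is a
collection of Lagrangian spheres $L_i$, indexed by the vertices of $\Gamma$,
such that adjacent spheres meet transversely in one point and non-adjacent
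spheres are disjoint. The twists along them satisfy the braid relations
\cite{Sei-3}, so they define a representation of the Artin group,
\begin{equation}\label{eq:rep}
B(\Gamma)\to\pi_0\Symp(X),\qquad s_i\mapsto[\tau_{L_i}].
\end{equation}
Mu\~noz-Ech\'aniz \cite[Question\,1.1]{ME} asks whether \eqref{eq:rep} is
faithful. This is known for Milnor fibers of type $A$ \cite{KS} and for certain
configurations of type $A$ in certain K3 surfaces \cite{Sei-1}. For K3 surfaces,
an abelianized version is proved in \cite{ME}, and a family of words in the
twists is studied in \cite{GWX}.

Call a homology class \emph{exceptional} if it is represented by an embedded
symplectic sphere of square $-1$. Our main result is:

\begin{thm}\label{t:main}
Let $(X,\omega)$ be a closed connected symplectic $4$-manifold, not
diffeomorphic to $S^2\times S^2$, and let $\{L_i\}$ be a $\Gamma$-configuration
in $X$ such that
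\begin{equation}\label{eq:perp}
[L_i]\cdot E=0\quad\text{for every $i$ and every exceptional class $E$.}
\end{equation}
Then the representation \eqref{eq:rep} is injective.
\end{thm}

Here $\Symp(X)$ has the $C^\infty$-topology, so isotopies need not be
Hamiltonian. Nothing is assumed about $\pi_1(X)$, $b^+(X)$, $c_1(X)$, or
$[\omega]$. For minimal $X$, condition \eqref{eq:perp} is empty, and we get:

\begin{cor}
On a closed connected minimal symplectic $4$-manifold other than
$S^2\times S^2$, every Dehn twist has infinite order in $\pi_0\Symp(X)$, and
every $\Gamma$-configuration gives an embedding of the pure Artin group into the
kernel of $\pi_0\Symp(X)\to\pi_0\Diff(X)$.
\end{cor}

\begin{remark}
Suppose that $X$ is neither rational nor ruled. Its exceptional classes are then
pairwise orthogonal, and the reflection in $[L_i]$ permutes them. Hence
\eqref{eq:perp} fails only if some $[L_i]$ is a difference $E-E'$ of two
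exceptional classes. The neighbours of such a sphere are differences as well, so
\eqref{eq:perp} is automatic on components of type $D$ or $E$. It also holds in
Du's question, whose answer is therefore yes. Indeed, there $b^+>1$, and for a
deformation $\omega'$ of the symplectic form the area of $[L]$ is at least that
of the canonical class. By Taubes' theorem, the latter area is at least
$\omega'(E)+\omega'(E')$, so $[L]\neq E-E'$.
\end{remark}

\begin{remark}
Known examples show that neither hypothesis can be dropped. The twist along the
antidiagonal of $S^2\times S^2$ has order two \cite{Sei-1}. Next, blow up any
symplectic 4-manifold at two points $\pm p$ of a Darboux chart, with small equal
weights. Exchanging the points gives a Dehn twist along a sphere of class
$E-E'$, and this twist has order two because $p$ ranges over a simply-connected
3-sphere. We do not determine the order of $\tau_L$ when \eqref{eq:perp} fails.
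It can also be infinite, as it is for the cubic surface \cite{T}.
\end{remark}

We now outline the proof. Collapsing the configuration turns $X$ into an
orbifold in which, for a generic almost-complex structure, no holomorphic sphere
passes through a singular point. As a consequence, if the configuration is
shrunk enough, then below any given energy the Floer theory of $X$ near the
spheres is that of a Milnor fiber. The shrinking has finite Hofer length, so
this partial information bounds Floer groups of the Milnor fiber in terms of
$X$. Applied to Lagrangian spheres, the bound forces the kernel of
\eqref{eq:rep} to be central. Applied to a non-trivial central element of the
kernel, it would make the symplectic cohomology of the Milnor fiber
finite-dimensional, which it is not.

Several ingredients are borrowed. The scarcity of spheres in irrational
4-manifolds is already behind Thm.\,\ref{t:seidel}. Floer theory below an energy
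threshold follows Chekanov \cite{Ch} and Oh \cite{Oh}. The count in
Lem.\,\ref{l:central} is a simple case of Keating's argument \cite{Ke}. The use
of symplectic cohomology to detect boundary twists of Liouville domains is due
to Biran-Giroux and Uljarevi\'c (see \cite{U}).

\section{Milnor fibers}\label{s:milnor}

This section collects what we need about the local model. Hamiltonian vector
fields are defined by $\omega(X_F,\cdot)=-dF$, and Floer groups have $\Z_2$
coefficients unless stated otherwise.

Let $\Gamma$ be connected, with $n$ vertices and Coxeter number $h$. Let
$\C^2/G$ be the corresponding simple singularity, and let $(M,\lambda)$ be the
Liouville completion of its Milnor fiber. The manifold $M$ is simply-connected
and has $c_1=0$. The boundary $S^3/G$ of the Milnor fiber has a contact form
whose Reeb flow is the action of the unit scalars \cite[\S\,4c]{Sei-2}. Linear
interpolation and Gray's theorem identify this form with the round one.
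Therefore there is a proper continuous function $\rho\colon M\to[0,\infty)$,
vanishing exactly on the skeleton, such that
\[
\{\rho>0\}=(\C^2-\{0\})/G,\qquad\rho=|z|,
\]
and $\lambda$ is the standard Liouville form on this set. Put
$M_r=\{\rho\leq r\}$. The Liouville flow provides diffeomorphisms $\kappa_\e$ of
$M$ with $\rho\circ\kappa_\e=\e\rho$ and $\kappa_\e^*\lambda=\e^2\lambda$.

Fix a function $H$ of $\rho$ which vanishes for $\rho\leq1/4$ and equals
$\pi\rho^2$ for $\rho\geq1/3$. Its flow is $z\mapsto e^{2\pi it}z$ outside
$M_{1/3}$, so its time-one map $b$ is supported in $M_{1/3}$. This is the
\emph{boundary twist}. We use the following known facts.

\begin{enumerate}[(M1)]
\item $M$ is symplectomorphic to the completed plumbing of copies of $T^*S^2$
along $\Gamma$, and the zero sections $V_1,\dots,V_n$ form a distinguished basis
of vanishing cycles (see \cite[\S\,3]{LU} and the references there). We write
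$\tau_i=\tau_{V_i}$.
\item The boundary twist is a power of the monodromy:
$b=(\tau_1\cdots\tau_n)^{\pm2h}$ in $\pi_0\Symp_c(M)$, the sign being a matter
of convention \cite[\S\,4c]{Sei-2}. The center of $B(\Gamma)$ is infinite cyclic
and contains $(s_1\cdots s_n)^h$ \cite{BS}.
\item $M_r$ is diffeomorphic, relative to its boundary, to the minimal
resolution of $\{|z|\leq r\}/G$ \cite{Br}.
\item The symplectic cohomology $SH(M;\C)$, which is the direct limit as
$a\to\infty$ of the Floer groups of Hamiltonians equal to $a\rho^2$ at infinity,
is infinite-dimensional \cite[\S\,5]{LU}. (For $\Gamma=A_1$ it is the homology
of the free loop space of $S^2$.)
\end{enumerate}

Let $\mathcal D$ be the $\Z$-graded derived Fukaya category of $M$. A Lagrangian
sphere defines an object $S$ of $\mathcal D$, unique up to shift, with
$\Hom^*(S,S)=H^*(S^2;\Z_2)$. The twist functor $T_S$ fits into exact triangles
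\begin{equation}\label{eq:triangle}
\Hom^*(S,S')\otimes S\to S'\to T_SS'\to,
\end{equation}
and the Dehn twist acts on Lagrangian spheres as $T_S$ does
\cite[Cor.\,17.17]{Sei-4}. Let $S_i$ be the object defined by $V_i$.

\begin{thm}[Brav-Thomas, {\cite[Thm.\,3.1]{BT}}]\label{t:BT}
The twist functors of an $ADE$ configuration of $2$-spherical objects in an
enhanced triangulated category over a field generate a faithful action of the
Artin group.
\end{thm}

Thus $s_i\mapsto T_{S_i}$ embeds $B(\Gamma)$ into the group of isomorphism
classes of autoequivalences of $\mathcal D$. We write $HF_M$ for Lagrangian
Floer homology computed in $M$.

\begin{lem}\label{l:central}
Let $\beta\in B(\Gamma)$, and let $\varphi$ be the corresponding word in the
$\tau_i$. Suppose that, for each $i$, the sphere $K=\varphi(V_i)$ satisfies
\[
\dim HF_M(V_i,K)=2\quad\text{and}\quad\dim HF_M(K,\tau_iK)\leq2.
\]
Then $\beta$ is central.
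\end{lem}

\begin{proof}
Let $T_\beta$ be the functor of $\beta$, and put $S=S_i$, $S'=T_\beta S_i$.
Applying $\Hom^*(S',\cdot)$ to \eqref{eq:triangle} gives
$\dim\Hom^*(S',T_SS')=4+2-2r$, where $r$ is the rank of the composition
\[
\Hom^*(S,S')\otimes\Hom^*(S',S)\to\Hom^*(S',S').
\]
Hence $r=2$, and this map is onto. Since $\Hom^0(S',S')=\Z_2$, there are
homogeneous morphisms $x,y$ with $xy=\id_{S'}$. Then $yx$ is a non-zero element
of $\Hom^0(S,S)=\Z_2$, so $S'$ is a shift of $S$. By the standard properties of
twist functors \cite{ST}, we have $T_\beta T_ST_\beta^{-1}\cong T_{S'}\cong T_S$.
By Thm.\,\ref{t:BT}, $\beta$ commutes with $s_i$.
\end{proof}

If $\Gamma$ has several components $\Gamma_j$, we let $M$ be the disjoint union
of their Milnor fibers $M^j$, with boundary twists $b_j$, and keep the rest of
the notation.

\section{Collapsing configurations}\label{s:collapse}

From now on, $X$ and $\{L_i\}$ are as in Thm.\,\ref{t:main}. Recall that being
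rational or ruled depends only on the diffeomorphism type (see \cite{MS-1}).

Our $X$ is neither rational nor ruled. Indeed, there is no sphere of square $-2$
in $\CP^2$, in its one-point blow-up, or in an $S^2$-bundle over a surface of
positive genus. In all other rational or ruled manifolds except
$S^2\times S^2$, the exceptional classes span the image of $\pi_2$ in $H_2$, and
\eqref{eq:perp} would give $[L_i]^2=0$.

\begin{thm}[Liu, Ohta-Ono; see {\cite[Cor.\,1.5]{MS-1}}]\label{t:liu}
If a closed symplectic $4$-manifold contains a connected embedded symplectic
surface $C$ with $c_1(C)\geq1$ which is not a sphere of square $-1$, then it is
rational or ruled.
\end{thm}

\begin{thm}[Li, \cite{Li}]\label{t:li}
A closed symplectic $4$-manifold which is neither rational nor ruled has
finitely many exceptional classes, and they are pairwise orthogonal. Every
smoothly embedded sphere of square $-1$ represents one of them, up to sign.
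\end{thm}

After applying some $\kappa_\e$, we may assume that the $V_i$ and the supports
of the $\tau_i$ lie in $M_{1/3}$. By Weinstein's theorem, $\bigcup L_i$ has a
neighbourhood symplectomorphic to a neighbourhood of the zero sections in the
plumbing. The Liouville flow of the plumbing preserves the zero sections and
contracts any compact set into that neighbourhood. So, by (M1), after
multiplying $\omega$ by a constant we may assume that
\[
M_{10}\subset X,\qquad V_i=L_i.
\]
For $\varphi\in\Symp_c(M)$ and small $\e$, the map
$\kappa_\e\varphi\kappa_\e^{-1}$ extends to $X$ by the identity. This defines a
homomorphism $\pi_0\Symp_c(M)\to\pi_0\Symp(X)$, through which \eqref{eq:rep}
factors.

Let $X_0$ be the orbifold obtained from $X$ by collapsing each component of the
skeleton to a point, and let $\Sigma\subset X_0$ be the finite set of these
points. Choose an $\omega$-compatible almost-complex structure $J$ on
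$X_0-\Sigma$ which is the standard one on $\{0<\rho\leq10\}$ and is generic
elsewhere. A continuous map from a Riemann surface to $X_0$ will be called
\emph{holomorphic} if it is $J$-holomorphic away from $\Sigma$ and, near
$\Sigma$, is holomorphic as a map to the affine variety $\C^2/G$.

\begin{lem}\label{l:spheres}
Every non-constant holomorphic sphere in $X_0$ covers an embedded sphere of
square $-1$ which is disjoint from $\Sigma$. There are finitely many such
embedded spheres.
\end{lem}

\begin{proof}
Let $Y\to X_0$ be the minimal resolution and $C\subset Y$ the preimage of
$\Sigma$. The structure $J$ extends to $Y$, and the extension is tamed by a
symplectic form. To construct one, replace $\omega$ on $\{\rho\leq2\}$ by a
semi-positive form $dd^ck(\rho^2)$, where $k$ is convex, vanishes near $0$, and
is affine for $\rho\geq1$. Take a K\"ahler form on the resolution of $\C^2/G$,
write it as $d\vartheta$ away from $C$, and add a small multiple of
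$d(\chi\vartheta)$, where $\chi=1$ for $\rho\leq3$ and $\chi=0$ for
$\rho\geq4$.

By (M3), there is an orientation-preserving diffeomorphism $Y\to X$ taking $C$
into $M_{10}$. In particular, $Y$ is neither rational nor ruled.

A non-constant holomorphic sphere in $X_0$ lifts to $Y$, where it covers a
simple sphere $u$ not contained in $C$. Since $\C^2/G$ is affine, $u$ enters the
region where $J$ is generic. Hence its index $2c_1(u)-2$ is non-negative.
Perturb $u$ to a symplectic immersion with positive double points \cite{McD} and
smooth them. By Thm.\,\ref{t:liu}, the result is a sphere of square $-1$. So $u$
itself is embedded and has square $-1$, by adjunction. By Thm.\,\ref{t:li} and
\eqref{eq:perp}, its class is orthogonal to $H_2(M_{10})$, and so to every
component of $C$. Positivity of intersections shows that $u$ misses $C$, and
that each of the finitely many possible classes contains at most one such
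sphere.
\end{proof}

Let $\cE$ be the union of these spheres. We may precompose the embedding
$M_{10}\to X$ with $\kappa_r$ for a small $r$ and rescale $\omega$, since this
changes the $L_i$ only by a Lagrangian isotopy. Thus we assume that
$\cE\cap M_{10}=\emptyset$. Give $X_0$ the path metric of
$\omega(\cdot,J\cdot)$, and extend $\rho$ to $X_0$ as the distance to $\Sigma$.
To disregard bubbling along $\cE$, we use the pseudo-metric
\[
\dist'(x,y)=\min\{\dist(x,y),\ \dist(x,\cE)+\dist(y,\cE)\},
\]
which is just $\dist$ if $\cE$ is empty.

We will consider Floer's equation
\begin{equation}\label{eq:floer}
\partial_su+J_t(u)\bigl(\partial_tu-X_{F_t}(u)\bigr)=0.
\end{equation}
For $0<\e<1$, say that $(J_t,F_t)$ is \emph{$\e$-admissible} if:
\begin{enumerate}[(i)]
\item on $\{\e\leq\rho\leq10\}$ we have $J_t=J$ and $F_t=-\delta\rho^2/2$, for a
constant $0\leq\delta\leq\e$;
\item outside $M_{10}$, the pair is $1$-periodic in $t$ and $\e$-close to
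$(J,0)$, in a fixed metric inducing the $C^\infty$-topology.
\end{enumerate}
There is no condition inside $M_\e$. On the region in (i), the local lifts $w$
of a solution to $\C^2$ satisfy
\begin{equation}\label{eq:linear}
\partial_sw+i\,\partial_tw=\delta w,
\end{equation}
that is, $e^{-\delta s}w$ is holomorphic.

An \emph{$\e$-curve} is a uniformly continuous map $v$ from $\C$ or $\C/i\Z$ to
$X_0$ which, on the open set $\{\rho\circ v>\e\}$, is a smooth solution of
\eqref{eq:floer} for some $\e$-admissible pair. Its \emph{energy} is the
integral of $|\partial_sv|^2$ over that set.

\begin{prop}\label{p:thin}
Let $A,\eta>0$. If $\e$ is small enough, then every $\e$-curve of energy at most
$A$ maps every disk of radius $1$ to a set of $\dist'$-diameter at most $\eta$.
\end{prop}

Near $\Sigma$, the following lemma will replace Gromov compactness.

\begin{lem}\label{l:rado}
Let $g_\nu$ be uniformly bounded continuous complex functions on a disk. Suppose
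that $g_\nu$ is holomorphic on $\{|g_\nu|>\gamma_\nu\}$, where
$0<\gamma_\nu\to0$, and that the Dirichlet integrals over these sets are
bounded. Then a subsequence converges locally uniformly to a holomorphic
function.
\end{lem}

\begin{proof}
The functions $\max(0,1-2\gamma_\nu/|g_\nu|)\,g_\nu$ are locally Lipschitz, have
bounded Dirichlet integrals, and are $2\gamma_\nu$-close to $g_\nu$. Fix a point
and a small $\sigma>0$. By the Courant-Lebesgue lemma, there is a closed disk
$D$ around this point, of radius between $\sigma$ and $\sqrt\sigma$, such that
$g_\nu(\partial D)$ lies in a closed disk $\Delta$ of radius
$O(|\log\sigma|^{-1/2})+2\gamma_\nu$.

Let $\Delta'=\{|z|\leq\gamma_\nu\}$. The set $O=\C-(\Delta\cup\Delta')$ is
connected and unbounded. Its subset $g_\nu(D)\cap O$ is bounded and relatively
closed. It is also open, by the open mapping theorem: $g_\nu$ is non-constant on
each component of $D\cap g_\nu^{-1}(O)$, because it maps the boundary of the
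component outside $O$. Hence this subset is empty. So the connected set
$g_\nu(D)$ lies in $\Delta\cup\Delta'$, and its diameter is
$O(|\log\sigma|^{-1/2}+\gamma_\nu)$.

It follows that the sequence is equicontinuous on compact sets. Any limit is
continuous and is holomorphic off its zero set, hence holomorphic by Rad\'o's
theorem.
\end{proof}

\begin{proof}[Proof of Prop.\,\ref{p:thin}]
We may assume $\eta<1$. Suppose that $v_\nu$ are counterexamples with
$\e_\nu\to0$, and regard them as maps on $\C$. Let $r_\nu$ be the largest number
such that $v_\nu$ maps every open disk of radius $r_\nu$ to a set of
$\dist'$-diameter at most $\eta$. We have $r_\nu\leq1$ by assumption, and
$r_\nu>0$ by uniform continuity. Choose $\zeta_\nu$ so that the map
\[
w_\nu(\zeta)=v_\nu(\zeta_\nu+r_\nu\zeta)
\]
takes $\{|\zeta|\leq2\}$ to a set of $\dist'$-diameter greater than $\eta$. On
each open unit disk $D$, the diameter is at most $\eta$. So, along a
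subsequence, one of two cases occurs.

\emph{Case 1: $w_\nu(D)\subset\{\rho\geq1\}$.} Here ordinary Gromov compactness
applies (see \cite[Ch.\,4,\,5]{MS-2}). A subsequence converges, away from
finitely many points, to a $J$-holomorphic map $w$, with trees of
$J$-holomorphic spheres attached to $w$ at these points. The spheres lie in
$\cE$. Hence $w_\nu\to w$ locally uniformly with respect to $\dist'$.

\emph{Case 2: $w_\nu(D)\subset\{\rho\leq2\}$, always near the same point of
$\Sigma$.} Let $P$ be a homogeneous $G$-invariant polynomial of degree $k>0$. By
\eqref{eq:linear}, the functions $e^{-k\delta_\nu r_\nu s}P(w_\nu)$ satisfy the
hypotheses of Lem.\,\ref{l:rado}. Three such polynomials embed $\C^2/G$ in
$\C^3$. So a subsequence of $w_\nu$ converges locally uniformly to a holomorphic
map $w$.

A diagonal argument now gives a holomorphic map $w\colon\C\to X_0$ whose image
has $\dist'$-diameter at least $\eta$. Thus $w$ is non-constant and is not
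contained in $\cE$, and $w^{-1}(\Sigma)$ is discrete. If the $v_\nu$ are planes,
or if $r_\nu\to0$, then $w$ has area at most $A$. Otherwise we may assume that
$r_\nu\to r>0$. Then $w$ has period $i/r$, and it has area at most $A$ on the
quotient cylinder.

In either case, $w$ is defined on a punctured sphere, and the punctures are
removable. Indeed, by finiteness of the area, each puncture is approached by
concentric circles whose images have length tending to $0$. Fix $\sigma>0$. The
annulus between any two sufficiently late circles has arbitrarily small area. By
the monotonicity lemma, applied to balls disjoint from $\Sigma$, its image lies
within $\sigma$ of the union of $\Sigma$ and the two boundary curves. Being
connected, the image has diameter $O(\sigma)$. So $w$ extends continuously. The
extension is holomorphic, by Riemann's theorem if the limit is in $\Sigma$ and
by the usual removal of singularities if not. We have found a non-constant
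holomorphic sphere which is not contained in $\cE$, contrary to
Lem.\,\ref{l:spheres}.
\end{proof}

We return to $X$ and deduce that curves of bounded energy are trapped near the
configuration.

\begin{lem}\label{l:trap}
Let $A>0$. The following holds for all small enough $\e$.
\begin{enumerate}[\normalfont(a)]
\item Let $J_t$ be compatible almost-complex structures on $X$, equal to $J$
outside $M_\e$, and let $K_0,K_1\subset M_{\e/3}$ be transverse Lagrangian
spheres. Then every $J_t$-holomorphic strip between $K_0$ and $K_1$ of area at
most $A$ lies in $M_\e$. For each $t$, every $J_t$-holomorphic disk on $K_0$ or
$K_1$ of area at most $A$ is constant, and every non-constant $J_t$-holomorphic
sphere of area at most $A$ has $c_1>0$.
\item Let $\varphi\in\Symp(X)$ be supported in $M_{\e/3}$, and let $(J_t,F_t)$
be $\e$-admissible. Let $u$ be a solution of \eqref{eq:floer} of energy at most
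$A$ which satisfies $u(s,t)=\varphi(u(s,t+1))$ and converges to orbits of $X_F$
as $s\to\pm\infty$. If the orbit at $+\infty$ lies in $M_\e$, then $u$ lies in
$M_4$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $q\colon X\to X_0$ be the identity outside $M_\e$, send $M_{\e/2}$ to
$\Sigma$, and be radial in between.

(a) Let $u$ be a strip, a disk, or a sphere which meets $M_\e$. In the first two
cases, extend $q\circ u$ to $\C$ by a constant. In the third, restrict it to
$\C$. The result is an $\e$-curve with $F=0$, and so are all its rescalings. By
Prop.\,\ref{p:thin}, the entire image has small $\dist'$-diameter. As $\cE$ is
disjoint from $M_{10}$, it follows that $u$ lies in $M_2$. Disks and spheres in
$M_2$ are constant by exactness, and strips lie in $M_\e$ by the maximum
principle. A sphere which misses $M_\e$ is $J$-holomorphic, so
Lem.\,\ref{l:spheres} applies to it.

(b) The map $q\circ u$ is an $\e$-curve on the cylinder. Fix $\eta<1/2$, less
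than half the injectivity radius of the cone along $\{2\leq\rho\leq4\}$. By
Prop.\,\ref{p:thin}, each loop $u(s,\cdot)$ which meets this shell has diameter
at most $\eta$. Suppose that $u$ leaves $M_4$. Let $s_0$ be the last moment when
$u(s,\cdot)$ meets $\{\rho\geq4\}$, and let $s_1>s_0$ be the first later moment
when it meets $M_2$. For $s\in[s_0,s_1]$, the loops lie in the shell and are
contractible there. So this part of $u$ lifts to a cylinder $w$ in $\C^2$, whose
loops still have diameter at most $\eta$. The mean $\bar w(s)=\int_0^1w(s,t)\,dt$
satisfies $\bar w'=\delta\bar w$ by \eqref{eq:linear}, so $|\bar w|$ is
non-decreasing. But $|\bar w(s_0)|\geq4-\eta$ and $|\bar w(s_1)|\leq2+\eta$.
\end{proof}

\section{Localizing Floer homology}\label{s:floer}

Every symplectic 4-manifold is strongly semipositive, so the classical
transversality and gluing theory suffices in this section. Let $\Lambda$ be the
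Novikov field of series $\sum a_kT^{\lambda_k}$, with $\lambda_k\to+\infty$, over
a field of characteristic $2$. The \emph{valuation} of a matrix over $\Lambda$
is the least exponent occurring in its entries.

\begin{lem}\label{l:algebra}
Let $d,Q,R$ be $k\times k$ matrices over $\Lambda$, with $d^2=0$. If
$\id-dQ-Qd-R$ has positive valuation, then $\dim H(d)\leq\rk R$.
\end{lem}

\begin{proof}
The determinant of $dQ+Qd+R$ has leading term $1$. Hence
$k\leq2\rk d+\rk R$, while $\dim H(d)=k-2\rk d$.
\end{proof}

\begin{prop}\label{p:lagr}
Let $K_0,K_1\subset M_{1/3}$ be Lagrangian spheres, and let $\psi$ be a
Hamiltonian diffeomorphism of $X$ such that $\psi(K_0)$ meets $K_1$ transversely
in $N$ points. Then $\dim HF_M(K_0,K_1)\leq N$.
\end{prop}

\begin{proof}
After a small Hamiltonian isotopy, absorbed into $\psi$, we may assume that
$K_0$ and $K_1$ are transverse. Put $K_j^\e=\kappa_\e(K_j)$. The isotopy
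$\e\mapsto K_j^\e$ is generated along $K_j^\e$ by a primitive of
$2\e\lambda|_{K_j}$, so it extends to a Hamiltonian isotopy of $X$ whose
Hamiltonian is bounded on $0<\e\leq1$. Combining these isotopies with $\psi$, we
find Hamiltonians $F^\e_t$ on $X$ with exactly $N$ chords from $K^\e_0$ to
$K^\e_1$, all non-degenerate, such that
\[
|F^\e_t|\leq c\quad\text{for a constant $c$ independent of $\e$.}
\]
Set $A=2c+1$, and take $\e$ as in Lem.\,\ref{l:trap}. Choose $J_t$ equal to $J$
outside $M_\e$ and generic inside. Let $C$ be the $\Lambda$-vector space with
basis $K_0^\e\cap K_1^\e$, and let $d$ count the rigid $J_t$-holomorphic strips
in $M_\e$ with weight $T^{\mathrm{area}}$. Areas are differences of actions, so
a diagonal change of basis turns $d$ into the Floer differential in $M$. Thus
$\dim H(d)=\dim HF_M(K_0,K_1)$. By Lem.\,\ref{l:trap}(a), $d$ accounts for all
rigid strips in $X$ of area at most $A$.

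Consider strips in $X$ between $K_0^\e$ and $K_1^\e$ which solve
\begin{equation}\label{eq:cont}
\partial_su+J_t\bigl(\partial_tu-\chi_\ell(s)X_{F^\e_t}(u)\bigr)=0,
\qquad\ell\geq0.
\end{equation}
Here the $\chi_\ell$ are bump functions of total variation at most $2$, with
$\chi_0=0$, and with $\chi_\ell=1$ on $[-\ell,\ell]$ and fixed profiles at the
two ends for large $\ell$. We make all moduli spaces regular by a small
perturbation of the Hamiltonian term. Up to the effect of this perturbation, the
energy of a solution is at most $\int u^*\omega+2c$.

No bubbling occurs in moduli spaces of dimension at most one and energy at most
$A$. Indeed, by Lem.\,\ref{l:trap}(a), there are no disk bubbles, and discarding
a sphere bubble lowers the index by at least $2$, leaving a solution in a space
of negative dimension.

Let $Q\colon C\to C$ count rigid pairs $(\ell,u)$. Let
$\Phi\colon C\to\Lambda^N$ and $\Psi\colon\Lambda^N\to C$ count rigid solutions
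of the two continuation equations into which \eqref{eq:cont} splits as
$\ell\to\infty$. In each case we count only solutions of energy at most $A$,
with the topological energy as the exponent of $T$.

Fix $a\leq0$ and consider the one-dimensional space of pairs $(\ell,u)$ with
$\int u^*\omega=a$. Its elements, and all pieces of their broken limits, have
energy less than $A$. Its boundary at $\ell=0$ consists of the constant strips
if $a=0$, and is empty otherwise. Its other ends are counted by the coefficient
of $T^a$ in $dQ+Qd+\Psi\Phi$. Hence $\id-dQ-Qd-\Psi\Phi$ has positive valuation.
As $\rk\Psi\Phi\leq N$, Lem.\,\ref{l:algebra} completes the proof.
\end{proof}

We turn to fixed points. Let $\{\varphi_t\}$ be a symplectic isotopy of $X$ from
the identity to $\varphi$, with flux $\theta$. Choose regular data with
$F_{t+1}=F_t\circ\varphi$ and $J_{t+1}=\varphi^*J_t$. A path with
$x(t)=\varphi(x(t+1))$ is called \emph{contractible} if the loop
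$t\mapsto\varphi_t(x(t))$, $t\in[0,1]$, is contractible. The action functional
is defined on a covering of the space of contractible paths, whose deck group is
the free abelian group
\[
\Pi=\pi_1(X)/\ker\theta\ \oplus\ \pi_2(X)/(\ker\omega\cap\ker c_1).
\]
Take $\Lambda$ over the fraction field of $\Z_2[\Pi]$. The complex $CF(\varphi)$
has the contractible orbits of $X_F$ as a basis. Once a lift of each orbit is
fixed, a rigid solution of \eqref{eq:floer} with $u(s,t)=\varphi(u(s,t+1))$
determines an element $g\in\Pi$. The differential $d$ counts it with weight
$gT^{\mathrm{energy}}$, the output being at $s=+\infty$. This is the
Floer-Novikov complex, with scalars extended to a field.

\begin{thm}[L\^e, Ono; \cite{LO-1,On,LO-2}, {\cite[\S\,3]{Le}}]\label{t:LO}
The dimension of the homology of $CF(\varphi)$ is the sum of the mod $2$ Novikov
Betti numbers of $\theta$. In particular, it is at most $\dim H_*(X;\Z_2)$.
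\end{thm}

We need only the upper bound. For $\theta=0$, the theorem is the usual
computation of Hamiltonian Floer homology.

\begin{prop}\label{p:twist}
If the integers $m_j$ are not all zero, then $\prod_jb_j^{m_j}$ is non-trivial
in $\pi_0\Symp(X)$.
\end{prop}

\begin{proof}
Suppose that it is trivial. After renumbering and, if necessary, inverting, we
have $m_1>0$. Fix a Morse function $f$ on $X_0-\Sigma$ equal to $-\rho^2/2$ for
$\rho\leq10$, and let $N$ be its number of critical points. Put
$r=\dim H_*(X;\Z_2)$. Fix an integer $m>0$, and set
\[
\varphi=\prod\nolimits_jb_j^{mm_j},\qquad
\varphi^\e=\kappa_\e\,\varphi\,\kappa_\e^{-1}.
\]
Choose a symplectic isotopy from the identity to $\varphi$ in $X$, and continue
it to $\varphi^\e$ by varying $\e$.

\smallskip
\emph{Step 1: Floer data.} For each small $\e$, choose regular $\e$-admissible
data for $\varphi^\e$ with $\delta>0$ and $|F_t|\leq1$, such that $F_t$ is a
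very small perturbation of $\delta f$ outside $M_{10}$. This is possible because
no orbit meets the shell $\{\e\leq\rho\leq10\}$, where the time-one flow is a
rotation through a small non-zero angle. So every trajectory, like every
non-constant sphere, has points outside the shell, where the data may be
perturbed. For $\delta$ small, there are $N$ orbits outside $M_{10}$. All other
orbits lie in $M_\e$, and we call them \emph{inner}.

Every path in $M_{10}$ with $x(t)=\varphi^\e(x(t+1))$ is contractible. To see
this, lift the isotopy to the universal cover of $X$. Its endpoint permutes the
disjoint copies of $M^j_{10}$ and acts trivially on homology. Each copy contains
a sphere of square $-2$, which has to meet its image. So each copy is preserved,
which means that the loop associated with $x$ lifts to a loop.

The space of such paths in $M^j_{10}$ is connected, and its fundamental group is
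generated by $\pi_2(M^j)$, which maps to zero in $\Pi$. So we can lift the inner
orbits in such a way that $g=1$ for all trajectories in $M_{10}$.

\smallskip
\emph{Step 2: a uniform homotopy.} Let $Z$ be the Liouville field of $M$. The
symplectic vector field $2(Z-\varphi_*Z)$ has a Hamiltonian $D$ supported in
$M_{1/3}$, and the isotopy $\e\mapsto\varphi^\e$ is generated by
$\e\,D\circ\kappa_\e^{-1}$. So $CF(\varphi^\e)$ is identified with a Floer
complex of $\varphi$ whose Hamiltonian is bounded independently of $\e$.

Compare it with one fixed Floer complex $(C',d')$ of $\varphi$. We have
continuation chain maps $\Phi\colon CF(\varphi^\e)\to C'$ and
$\Psi\colon C'\to CF(\varphi^\e)$, and a homotopy $Q_1$ with
$\id=\Psi\Phi+dQ_1+Q_1d$. By the usual energy estimate, their valuations are
bounded below independently of $\e$. By Thm.\,\ref{t:LO}, on $C'$ we can write
$\id=P'+d'Q'+Q'd'$ with $\rk P'\leq r$. Put $P=\Psi P'\Phi$ and
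$Q=Q_1+\Psi Q'\Phi$. Then
\begin{equation}\label{eq:homotopy}
\id=P+dQ+Qd,\qquad\rk P\leq r,
\end{equation}
and the valuation of $Q$ is at least $-c$, where $c>0$ does not depend on $\e$.
Set $A=c+1$, and fix $\e$ as in Lem.\,\ref{l:trap}.

\smallskip
\emph{Step 3: the inner complex.} Write
$CF(\varphi^\e)=C_1\oplus C_2$, where $C_1$ is spanned by the inner orbits and
$\dim C_2\leq N$. Subscripts will denote the corresponding blocks of matrices.
Let $d_0\colon C_1\to C_1$ count the trajectories which stay in $M_4$.

Extend the data from $M_{10}$ to $M$ by the standard complex structure and the
function $-\delta\rho^2/2$. By \eqref{eq:linear}, $\log\rho$ is subharmonic
along any solution wherever $\rho>\e$, so all trajectories in $M$ stay in
$M_\e$. Hence, up to a diagonal change of basis, $d_0$ is the Floer differential
of $\varphi^\e$ in $M$. On $M^j$, the map $\varphi^\e$ is the time-one map of
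$mm_j\e^2H\circ\kappa_\e^{-1}$. Applying the time-$t$ map of this Hamiltonian to
$u(s,t)$ identifies the part of $(C_1,d_0)$ belonging to $M^1$ with the Floer
complex of a periodic Hamiltonian $H_m$ on $M^1$ such that
\[
H_m=(\pi mm_1-\delta/2)\,\rho^2\quad\text{for $\rho\geq\e$.}
\]

By Lem.\,\ref{l:trap}(b), both $d_{11}-d_0$ and $d_{12}\colon C_2\to C_1$ have
valuation at least $A$. The $(1,1)$-block of \eqref{eq:homotopy} therefore shows
that
\[
\id-d_0Q_{11}-Q_{11}d_0-(P_{11}+Q_{12}d_{21})
\]
has valuation at least $A-c>0$. The last bracket has rank at most $r+N$. By
Lem.\,\ref{l:algebra},
\begin{equation}\label{eq:bound}
\dim HF(H_m;\Z_2)\leq\dim H(d_0)\leq r+N.
\end{equation}

The right-hand side of \eqref{eq:bound} does not depend on $m$. The Floer
complex of $H_m$ is defined over $\Z$, so the same bound holds over $\C$. The
slopes of the $H_m$ tend to infinity. Hence $\dim SH(M^1;\C)\leq r+N$, contrary
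to (M4).
\end{proof}

\section{Proof of Theorem\,\ref{t:main}}

Let $\beta=(\beta_j)\in\prod_jB(\Gamma_j)$ lie in the kernel of \eqref{eq:rep}.
Let $\varphi$ be the corresponding word in the twists $\tau_i$. It is supported
in $M_{1/3}$.

Fix $i$, and put $K=\varphi(V_i)$. As $\varphi$ is symplectically isotopic to
the identity in $X$, the sphere $K$ is Lagrangian isotopic to $V_i$ in $X$. The
same then holds for $\tau_iK$, since $\tau_iV_i=V_i$. Lagrangian isotopies of
2-spheres extend to Hamiltonian isotopies, and a Lagrangian sphere meets a
suitable Hamiltonian push-off of itself transversely in two points. So
Prop.\,\ref{p:lagr} gives
\[
\dim HF_M(V_i,K)\leq2\quad\text{and}\quad\dim HF_M(K,\tau_iK)\leq2.
\]
The first inequality is an equality, because the Euler characteristic of that
group is $\pm[V_i]\cdot[K]=\pm2$. By Lem.\,\ref{l:central}, each $\beta_j$ is
central in $B(\Gamma_j)$.

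Suppose that $\beta\neq1$. By (M2), some positive power of $\beta$ is mapped by
\eqref{eq:rep} to $\prod_jb_j^{m_j}$, where the $m_j$ are not all zero. This
class is non-trivial by Prop.\,\ref{p:twist}, which is impossible as $\beta$
lies in the kernel. Therefore $\beta=1$. \qed

\end{document}
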